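\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fT}{{\mathfrak T}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bP}{{\mathbf P}}
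\newcommand{\bT}{{\mathbf T}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\odd}{{\mathrm{odd}}}
\newcommand{\ev}{{\mathrm{ev}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\EM}{EM}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Wall-crossing in Witt cohomology]{Wall-crossing in Witt cohomology and the rationality of quadratic stable pair invariants}
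\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a wall-crossing formula for virtual fundamental classes in Witt sheaf cohomology, over a field $k$ of characteristic zero. The formula retains all the torsion of the Witt ring $W(k)$. We deduce the quadratic analog of the Pandharipande-Thomas rationality conjecture, with descendents, for superpositive curve classes on spin threefolds. This includes all curve classes on $\P^3$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The rationality conjecture of Maulik-Nekrasov-Okounkov-Pandharipande \cite{MNOP}, in the form given to it by Pandharipande and Thomas \cite{PT}, predicts that the stable pair invariants of a threefold in a fixed curve class are the coefficients of a rational function. Bridgeland \cite{Bridgeland} and Toda \cite{Toda} proved it for Calabi-Yau threefolds. Anderson-Joyce \cite{AJ} and Karpov-Moreira \cite{KaMo} have recently proved it for Fano threefolds, with all descendent insertions. These proofs rest on wall-crossing formulas, which describe how virtual integrals change with the stability condition.

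Levine \cite{LevineVirt} has constructed virtual fundamental classes whose degrees are quadratic forms, and in \cite{LevineLoc} he proved a localization formula for them, for actions of the normalizer of the torus in $\SL_2$; see \cite{DAngelo} for an extension to other theories. Viergever \cite{Viergever} and Levine-Viergever \cite{LV} applied this to the Hilbert schemes of points on $\P^3$ and $(\P^1)^3$. The method needs a group action on the threefold. It also inverts an integer that may be even, and then only the signatures of the invariant survive.

Our aim is to supply a wall-crossing formula in this setting, and to apply it to curves. The known proofs, due to Mochizuki \cite{Mochizuki} and Joyce \cite{Joyce}, do not carry over, for two reasons. They localize with respect to $\G_m$, while Euler classes of line bundles vanish in Witt cohomology. They also divide by Euler characteristics of full flag varieties, which are zero in $W(k)$. We give a different argument, which leads to a different formula.

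Here is the setting; details are in \S\ref{sec:Wall}. A \emph{wall} is an abelian category whose objects are thought of as semistable. It contains \emph{framed} objects $E$, such as sheaves with a section, and \emph{unframed} objects $F$, and both have quasi-smooth moduli stacks. The moduli spaces on the two sides of the wall are $M^+_\alpha$ and $M^-_\alpha$. They parametrize the framed objects of class $\alpha$ having no unframed quotient, respectively no unframed subobject.

We choose an exact functor $V$ to vector spaces, of dimension $v(\gamma)$ on objects of class $\gamma$. It must satisfy an explicit lower bound, which one can arrange by replacing $V$ with a multiple. Let $U$ be the standard representation of $\SL_2$ and let $e$ be its Euler class. Let $J_\gamma$ be the projective $\SL_2$-scheme of unframed objects $F$ of class $\gamma$, together with a map $V(F)\to U$ that vanishes on no non-zero subobject. Finally, $N_\gamma$ is the virtual normal bundle of the locus of direct sums $E\oplus F$, and $\nu(W)=e(W\otimes U)\,e^{-\rk W}$.

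\begin{IntroThm}[Wall-crossing, see Theorem~\ref{thm:WC}]\label{IntroThm:WC}
Let $k$ be a field of characteristic zero. Let $\tau$ be a Witt cohomology class on the stack of framed objects of class $\alpha$, with degree the virtual dimension and twist the determinant of the obstruction theory. Then
\[
\int_{[M^+_\alpha]^\vir}\tau-\int_{[M^-_\alpha]^\vir}\tau
=\sum_{\gamma\neq0}\ \int_{[M^-_{\alpha-\gamma}]^\vir\times[J_\gamma]^\vir}
\frac{e^{v(\gamma)}\cdot\tau(E\oplus F)}{e(N_\gamma)\cdot\nu(V(E)^\vee)}
\]
in $W(k)\otimes\Z_{(2)}$.
\end{IntroThm}

The map $W(k)\to W(k)\otimes\Z_{(2)}$ is injective, so this determines the left-hand side in $W(k)$. No group action on the underlying variety is assumed.

Now let $X$ be a smooth projective threefold over $k$ with a \emph{spin structure} $K_X\cong L^{\otimes2}$, and let $P_n(X,\beta)$ be the space of stable pairs $\sO_X\to F$. We show in \S\ref{sec:Orient} that the determinant of the obstruction theory is, modulo squares, the pull-back of a line bundle $\sL$ along the map $\rho\colon P_n(X,\beta)\to\sC_\beta$ to the Chow variety. Here $\sL$ does not depend on $n$. Following \cite{AJ}, we call $\beta$ \emph{superpositive} if $-K_X\cdot C>0$ for every component $C$ of every effective cycle of class $\beta$. On a Fano threefold this always holds.

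\begin{IntroThm}[Rationality, see Theorem~\ref{thm:Rat}]\label{IntroThm:Rat}
Let $X$ be a smooth projective spin threefold over a field $k$ of characteristic zero, and let $\beta$ be superpositive. Take $\theta\in H^a(\sC_\beta,\sW(\sL))$, vector bundles $A_1,\ldots,A_s$ on $X$, and integers $m_i\ge0$ with $a+4\sum_i m_i=-K_X\cdot\beta$. Then
\[
Z(q)=\sum_nq^n\int_{[P_n(X,\beta)]^\vir}\rho^*\theta\cdot\prod_ip_{m_i}\bigl(R\Gamma(F\otimes A_i)\bigr)\ \in\ W(k)((q))
\]
becomes a Laurent polynomial after multiplication by $(1-q^M)^D$, for some $M,D>0$.
\end{IntroThm}

The $p_m$ are Pontryagin classes, which take the place of the descendents. For $\P^3$ and $(\P^1)^3$ the bundle $\sL$ is a square, so all the $P_n(X,\beta)$ are oriented and one may take $\theta=1$. We do not prove the functional equation under $q\mapsto q^{-1}$. Nor do we treat Calabi-Yau classes, for which the stacks on the walls are not quasi-smooth.

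We collect background in \S\ref{sec:Prelim}. In \S\ref{sec:Loc} we give the form of virtual localization that we need. The idea of inverting the Euler class $e$ is that of \cite{LevineLoc}. We localize to the fixed locus of the center of $\SL_2$, so that only odd integers have to be inverted. The proof is the classical concentration argument, followed by the ``basic case'' of Graber-Pandharipande \cite{GP}.

The central argument is in \S\ref{sec:Wall}. We enlarge the moduli problem by adding a map $V(E)\to U$, and show by a dimension estimate that the enlarged problem has no wall-crossing. Localization on the two sides of the enlarged wall then gives Theorem~\ref{IntroThm:WC}. The device of adding many sections to make a locus negligible has been used by Marian \cite{Marian} for bundles on curves, and by Meinhardt-Reineke \cite{MR} for quivers. For our application the size of $V$ must be bounded in terms of the \emph{virtual} dimensions of the framed moduli spaces. We achieve this by a second localization.

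In \S\ref{sec:Pairs} we describe the walls for pairs on a threefold. As in \cite{AJ}, we vary the stability parameter of a pair, in the manner of Thaddeus \cite{Thaddeus}. The descent to the Chow variety in \S\ref{sec:Orient} uses a theorem of Koll\'ar-Voisin \cite{KV}. It is close to the work of Ross \cite{Ross} on the incidence divisor, and is a counterpart for curves of Levine's orientation of the Hilbert scheme of points (see \cite[\S1.3]{LV}). We prove Theorem~\ref{IntroThm:Rat} in \S\ref{sec:Rat}. Its overall plan, to exploit the periodicity of the walls under tensoring with an ample bundle, is that of \cite{Bridgeland, Toda, AJ, KaMo}.

\section{Preliminaries and background}\label{sec:Prelim}

Throughout, $k$ is a field of characteristic zero and schemes are quasi-projective over $k$. An action of a reductive group is assumed to lift to an ample line bundle. A \emph{Jouanolou cover} of $S$ is an affine scheme that is a torsor under a vector bundle on $S$. Such covers exist, also equivariantly \cite{Hoyois}.

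\subsection{Cohomology and Borel-Moore homology}
Let $\sE=\EM(\sW_*)\in\SH(k)$ be the spectrum representing Witt sheaf cohomology. For a line bundle $L$ on a scheme $S$, we write $H^a(S,L)$ and $H_a(S,L)$ for the $\sE$-cohomology and Borel-Moore homology with coefficients in $\sW(L)$. We refer to \cite{DJK} and \cite[\S1]{LevineLoc} for products, push-forward, refined Gysin maps and localization sequences. We often omit the twist $L$. We use the following facts.

\begin{enumerate}
\item[(H1)] The groups depend on $L$ only modulo squares. An automorphism $u$ of $L$ acts by the class $\langle u\rangle$, whose square is $1$. The groups are homotopy invariant. By cdh descent \cite{Cisinski}, they do not change under reduction or seminormalization.
\item[(H2)] $H_*(S,L)$ is the homology of the Rost-Schmid complex. Hence $H_a(S,L)=0$ unless $0\le a\le\dim S$, and each class in $H_a(S,L)$ is pushed forward from a closed subset of dimension at most $a$. Also, $H_0(\Spec k)=W(k)$.
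\item[(H3)] The Euler class $e(W)\in H^{\rk W}(S,\det W)$ of a vector bundle is multiplicative in exact sequences, and $e(W^\vee)=\pm e(W)$. It vanishes if $W$ has odd rank or has a nowhere vanishing section. The total Pontryagin class $p=\sum_mp_m$, with $p_m\in H^{4m}(S)$, is multiplicative, and so extends to $K_0(S)$.
\end{enumerate}
For (H3) see \cite{Anan, LevineBG}. The case of singular $S$ follows from the smooth case, since on a Jouanolou cover exact sequences split and bundles are pulled back from Grassmannians.

The torsion of $W(k)$ is $2$-primary, so $W(k)$ injects into $W(k)\otimes\Z_{(2)}$. \emph{In all proofs we tensor these groups with $\Z_{(2)}$.}

\begin{lemma}\label{lem:Strata}
Let $S$ be stratified by $r$ locally closed subschemes, coming from a filtration by closed subsets. If a cohomology class $x$ vanishes on each stratum, then $x^r=0$.
\end{lemma}

\begin{proof}
Let $j$ be an open immersion with closed complement $i$. If $i^*x=0$, then $x\colon1_S\to\sE_S$ factors through $j_!j^*\sE_S$; we omit the suspensions. If $j^*y=0$, then multiplication by $y$ is zero on $j_!j^*\sE_S$. Thus $xy=0$, and the lemma follows by induction.
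\end{proof}

\subsection{Equivariant theory}\label{subsec:Equiv}
Let $G=\SL_2$, with center $\mu_2$ and standard representation $U$. For a $G$-scheme $S$, let $S_j=S\times^GE_jG\to B_j$ be the algebraic Borel construction \cite[\S3]{LevineLoc}. Set
\[
H^a_G(S)=\lim_jH^a(S_j),\qquad H^G_a(S)=H_{a+\dim B_j}(S_j)\quad(j\gg0).
\]
The groups $H^G_a(S)$ have localization sequences, and they vanish for $a>\dim S$.

Let $e=e(U)$. If $G$ acts trivially on $S$, then
\[
H^*_G(S)=H^*(S)[e],\qquad H_*^G(S)=H_*(S)[e],
\]
because the powers of $e$ split $\sE\otimes BG_+$ into a sum of shifts of $\sE$ (see \cite{Anan}). The coefficient of a given power of $e$ can be read off from a single $S_j$. By \cite[Theorem 8.1]{LevineBG},
\begin{equation}\label{eqn:Sym}
e(\Sym^{2r-1}U)=1\cdot3\cdots(2r-1)\cdot e^r,
\end{equation}
for a suitable trivialization of the determinant.

Let $W$ be a vector bundle on a scheme $S$ with trivial action. We identify $\det(W\otimes U)$ with $(\det W)^{\otimes2}$, compatibly with exact sequences in $W$, and put $\nu(W)=e(W\otimes U)\,e^{-\rk W}$. Then
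\begin{equation}\label{eqn:Nu}
\nu(W)\in1+\sum_{i>0}H^{2i}(S)\,e^{-i}.
\end{equation}
Indeed, it suffices to compute the leading coefficient on a Grassmannian, where $H^0=W(k)$, and hence at a rational point. The class $\nu$ is multiplicative. By Lemma~\ref{lem:Strata}, both $\nu(W)$ and $p(W)$ are \emph{unipotent}, that is, of the form $1+x$ with $x$ nilpotent. In particular $\nu$ extends to $K_0(S)$.

If $J$ is a projective $G$-scheme and $c\in H^G_*(J)$, we have integration along the fiber,
\[
\int_c\colon H^*_G(S\times J)\to H^*(S)[e].
\]
To define it, view $c$ as a bivariant class for $J_j\to B_j$ and change base to $S\times B_j$ \cite{DJK}. This map is natural in $S$. For projective $S$ and $c'\in H_*(S)$ we have $\int_{c'\times c}=\int_{c'}\int_c$.

\subsection{Virtual fundamental classes}\label{subsec:Vir}
Let $\bX$ be a quasi-smooth derived Artin stack of finite type over $k$, with tangent complex $\T$, and let $\fX$ be the underlying reduced stack. Let $f\colon T\to\fX$ be a smooth morphism from a scheme.

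If $T$ is affine, then $f$ lifts to a smooth morphism $\bT\to\bX$, uniquely up to isomorphism. Indeed, $\bX$ is obtained from $\fX$ by finitely many square-zero extensions, and the obstructions to existence and uniqueness lie in the higher coherent cohomology of $T$. The derived scheme $\bT$ is quasi-smooth, so we have a virtual fundamental class \cite{LevineVirt, Khan}
\[
[T]^\vir\in H_{\rk\T+\dim f}(T,\ \det f^*\T\otimes\det T_f).
\]
For the derived zero locus of a section of a bundle $E$ on a smooth scheme $A$, both constructions give the refined Gysin pull-back $0_E^![A]$. Every affine $\bT$ has this form, as we recall in the proof of Proposition~\ref{prop:Loc}.

These classes are compatible with smooth pull-back and with external products \cite{Khan}. We may therefore define $[T]^\vir$ for any $T$ by means of a Jouanolou cover, and the two compatibilities persist. If $G$ acts on $T$ and $f$ factors through $[T/G]$, then the classes $[T_j]^\vir$ define an equivariant class, again written $[T]^\vir$.

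By a cohomology class on $\fX$ we mean a system of classes on the schemes over $\fX$, compatible with pull-back. It induces an equivariant class on each such $G$-scheme $T$.

\section{Localization to the fixed locus of the center}\label{sec:Loc}

For a $G$-scheme $S$, we give the fixed locus $S^{\mu_2}$ the reduced structure. If $\mu_2$ acts trivially on $S$, an equivariant perfect complex is the sum of an \emph{even} and an \emph{odd} part, on which $-1\in G$ acts by $1$ and by $-1$. An odd representation $W$ is a sum of odd symmetric powers of $U$. So by \eqref{eqn:Sym}, $e(W)$ is a unit times a power of $e$.

\begin{lemma}\label{lem:Conc}
1. For a $G$-scheme $S$, push-forward gives an isomorphism
\[
H^G_*(S^{\mu_2})[1/e]\xrightarrow{\sim}H^G_*(S)[1/e].
\]
2. Suppose $\mu_2$ acts trivially on $S$. Then the Euler class of an odd vector bundle is invertible in $H^*_G(S)[1/e]$. The Euler class extends to odd perfect complexes, multiplicatively in distinguished triangles. If there is an odd perfect complex of odd rank, then $H^*_G(S)[1/e]=0$.
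\end{lemma}

\begin{proof}
For (1), the localization sequence and a Jouanolou cover reduce us to showing that $H^G_*(S)[1/e]=0$ if $S$ is affine and $S^{\mu_2}$ is empty. In this case the odd functions generate the unit ideal. Thus there is an odd representation $W$ such that $W\otimes\sO_S$ has a nowhere vanishing invariant section. Hence $e(W)$ vanishes on $S$, and $e$ is nilpotent.

For (2), we may assume that $S$ is affine, since the fixed locus of an equivariant Jouanolou cover is again a Jouanolou cover. An odd bundle $N$ is then a direct summand of $W\otimes\sO_S$ for an odd representation $W$. So $e(N)$ divides $e(W)$, and is invertible. An odd perfect complex is represented by a bounded complex $N^\bullet$ of odd bundles, and we put $e(N^\bullet)=\prod_ie(N^i)^{(-1)^i}$. If some $N^i$ has odd rank on a component of $S$, then $e(N^i)$ is both zero and invertible there, so the localized ring of that component vanishes. On the other components, acyclic complexes split, and the Whitney formula shows that $e(N^\bullet)$ is well defined and multiplicative.
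\end{proof}

By the last assertion, we may always assume that odd complexes have even rank. They then cause no signs when determinant lines are reordered.

\begin{proposition}\label{prop:Loc}
Let $\bX$ be as in \S\ref{subsec:Vir}, and let $T$ be a $G$-scheme with a smooth morphism $f\colon T\to\fX$ factoring through $[T/G]$. Let $i\colon Z\to T$ be the inclusion of $T^{\mu_2}$. Then $Z$ is smooth over the reduction of the quasi-smooth stack $\Map(B\mu_2,\bX)$, and so has a class $[Z]^\vir$. Let $N$ be the odd part of $i^*(f^*\T\oplus T_f)$. Then
\[
[T]^\vir=i_*\bigl(e(N)^{-1}\cap[Z]^\vir\bigr)\in H^G_*(T)[1/e].
\]
\end{proposition}

\begin{proof}
Suppose first that $T$ is affine. As $G$ is linearly reductive, the lift $\bT\to\bX$ can be chosen equivariantly. Passing to homotopy fixed points of $\mu_2$ replaces tangent complexes by their even parts. Hence $\Map(B\mu_2,\bX)$ is quasi-smooth and $\bT^{h\mu_2}\to\Map(B\mu_2,\bX)$ is smooth. The reduction of $\bT^{h\mu_2}$ is $Z$.

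Next, $\bT$ is the derived zero locus of an invariant section $s$ of a $G$-bundle $E$ on a smooth $G$-scheme $A$. To see this, embed $\bT$ in a representation $W$. Its conormal bundle is a summand of $W'\otimes\sO$ for a representation $W'$. It is therefore pulled back from the smooth affine variety $D$ of idempotents in $\End(W')$. The conormal bundle of $\bT$ in $A=W\times D$ is then the restriction of a bundle $E^\vee$ on $A$. Lift this identification to an equivariant map from $E^\vee$ to the homotopy fiber of $\sO_A\to\sO_\bT$. We obtain a section $s$ and a closed immersion of $\bT$ in its derived zero locus, with vanishing cotangent complex. This immersion is open, and we shrink $A$.

The scheme $A^{\mu_2}$ is smooth, with odd normal bundle $N_A$. By Lemma~\ref{lem:Conc} and the self-intersection formula, $[A]$ is the push-forward of $e(N_A)^{-1}\cap[A^{\mu_2}]$. Apply $0_E^!$, which commutes with push-forward and with cap products. On $A^{\mu_2}$ the section $s$ lies in $E^\ev$, and as a section of $E^\ev$ it has derived zero locus $\bT^{h\mu_2}$. The excess intersection formula gives $0_E^![A^{\mu_2}]=e(E^\odd)\cap[Z]^\vir$. Since $e(N)=e(N_A)\,e(E^\odd)^{-1}$, the formula follows.

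In general, let $p\colon\tilde T\to T$ be an equivariant Jouanolou cover, a torsor under a bundle $Q$. Then $\tilde Z=\tilde T^{\mu_2}$ is a $Q^\ev$-torsor over $Z$, and $p^{-1}(Z)$ is the vector bundle $Q^\odd$ over $\tilde Z$. By the self-intersection formula, the push-forward of $e(Q^\odd)^{-1}\cap[\tilde Z]^\vir$ to $p^{-1}(Z)$ is $p^![Z]^\vir$. So the formula for $\tilde T$ is the pull-back of the formula for $T$, and $p^!$ is an isomorphism.
\end{proof}

\section{The wall-crossing formula}\label{sec:Wall}

\subsection{Walls}

\begin{definition}\label{def:Wall}
A \emph{wall} consists of the following data.
\begin{enumerate}
\item For each algebraically closed field $K\supset k$, a $K$-linear abelian category $\sA_K$ with finite-dimensional Hom spaces, and an exact linear functor $\varphi$ to vector spaces. An object $F$ is \emph{unframed} if $\varphi(F)=0$. A \emph{framed object} is an object $E$ with an isomorphism $\varphi(E)\cong K$. Objects have classes in a fixed abelian group, additive in exact sequences.
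\item Quasi-smooth derived Artin stacks $\bP_\alpha$ and $\bM_\gamma$ of finite type over $k$, with $\bM_0=\Spec k$. Their groupoids of $K$-points consist of the framed objects of class $\alpha$ and the unframed objects of class $\gamma$. The stack $\bP_\alpha$ has constant virtual dimension $d(\alpha)$. We write $\fP_\alpha$ and $\fM_\gamma$ for the reductions.
\item Isomorphisms
\[
\coprod_\gamma\bP_{\alpha-\gamma}\times\bM_\gamma\cong\Map(B\mu_2,\bP_\alpha),
\]
with finitely many non-empty terms. On reductions they send $(E,F)$ to $E\oplus F$ with the involution $(1,-1)$.
\end{enumerate}
We require two properties.
\begin{enumerate}
\item[(a)] Each of $\fP_\alpha$ and $\fM_\gamma$ is the quotient stack of a scheme by a reductive group, and this scheme has a projective good quotient, written $Y_\alpha$ or $Y_\gamma$.
\item[(b)] Maps from $[\A^1/\G_m]_K$ to these stacks correspond to objects with a finite decreasing $\Z$-filtration, whose graded pieces $\gr^i$ are unframed for $i\ne0$. The origin maps to the associated graded object.
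\end{enumerate}
The classes may be confined to any set that is closed under passing to subquotients.

A \emph{test functor} is an exact linear functor $V$ from the $\sA_K$ to vector spaces that is non-zero on non-zero unframed objects. It must be given by vector bundles on the $\fP_\alpha$ and $\fM_\gamma$, compatibly with the direct sums in (3) and the filtrations in (b). We denote their ranks by $v(\alpha)$ and $v(\gamma)$.
\end{definition}

Fix a wall and a test functor. Let $N_\gamma$ be the odd part of the tangent complex of $\bP_\alpha$, pulled back to $\fP_{\alpha-\gamma}\times\fM_\gamma$.

For vector spaces $A$ and $B$, let $\fT_\alpha(A,B)$ be the total space of $\Hom(V,A)\oplus(V\otimes B)$ over $\fP_\alpha$. We write its points as $(E,w,u)$, with $w\colon V(E)\to A$ and $u\in V(E)\otimes B$. It has a good quotient $Y_\alpha(A,B)$, affine over $Y_\alpha$. Define two substacks:
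\begin{align*}
T^+_\alpha(A,B)&=\{u\text{ has non-zero image in every non-zero unframed quotient of }E\},\\
T^-_\alpha(A,B)&=\{w\text{ is non-zero on every non-zero unframed subobject of }E\}.
\end{align*}
We put $M^\pm_\alpha=T^\pm_\alpha(0,0)$. Similarly, let $J_\gamma(A)$ be the stack of $(F,w)$, with $F\in\fM_\gamma$ and $w\colon V(F)\to A$ non-zero on every non-zero subobject. Let $J'_\gamma(B)$ be the stack of $(F,u)$, with $u\in V(F)\otimes B$ non-zero in every non-zero quotient.

\begin{lemma}\label{lem:GIT}
1. $T^\pm_\alpha(A,B)$ is open in $\fT_\alpha(A,B)$. It is a scheme, and the map $\pi^\pm\colon T^\pm_\alpha(A,B)\to Y_\alpha(A,B)$ is projective. Likewise $J_\gamma(A)$ and $J'_\gamma(B)$ are projective schemes, smooth over $\fM_\gamma$.\\[2pt]
2. The intersection $T^+_\alpha(A,B)\cap T^-_\alpha(A,B)$ is the preimage of an open subscheme of $Y_\alpha(A,B)$, and maps isomorphically onto it. The complement is the union of the images of the stacks $\fT_{\alpha-\gamma}(A,B)\times\fM_\gamma$, for $\gamma\ne0$.
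\end{lemma}

\begin{proof}
A map $[\A^1/\G_m]\to\fT_\alpha(A,B)$ through $(E,w,u)$ is a filtration as in (b), such that $u\in V(E^{\ge0})\otimes B$ and $w$ vanishes on $V(E^{\ge1})$. The weight of $\det V$ at the origin is $\sum_ii\cdot v(\gr^i)$, up to a fixed sign. At a point of $T^+_\alpha(A,B)$ we must have $E=E^{\ge0}$, so this sum is non-negative. At any other point, an unframed quotient in which $u$ vanishes gives a filtration for which the sum is negative. The same holds for $T^-_\alpha(A,B)$, with the opposite signs.

By the Hilbert-Mumford criterion, applied over affine open subsets of $Y_\alpha$, the two substacks are thus the semistable loci of $\det V$ and of its inverse. So they are open, and their good quotients are projective over $Y_\alpha(A,B)$.

Let $g$ be an automorphism of $(E,w,u)$. The image of $g-1$ is unframed. It is a quotient in which $u$ vanishes, and a subobject on which $w$ vanishes. So $g=1$ on either substack, and these substacks coincide with their good quotients.

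The same argument applies to $J_\gamma(A)$ and $J'_\gamma(B)$. Here the good quotient of the ambient vector bundle is $Y_\gamma$, because the scalars contract its fibers.

For (2), the intersection consists of the points with no non-trivial filtration. These are the points with closed orbit and finite stabilizer, which gives the first assertion. Any other point has a two-step filtration, and has the same image in $Y_\alpha(A,B)$ as the associated graded point.
\end{proof}

If a reductive group acts on $A$ and $B$, these constructions are equivariant, and $\det V$ provides the required linearizations.

\begin{lemma}\label{lem:Fixed}
1. Let $\mu_2$ act by $w\mapsto-w$. The fixed locus in $Y_\alpha(A,0)$ is $Y_\alpha$, and
\[
T^+_\alpha(A,0)^{\mu_2}=M^+_\alpha,\qquad T^-_\alpha(A,0)^{\mu_2}=\coprod_\gamma M^-_{\alpha-\gamma}\times J_\gamma(A).
\]
2. Let $\mu_2$ act by $(w,u)\mapsto(w,-u)$. The fixed locus in $Y_\alpha(A,B)$ is $Y_\alpha(A,0)$, and
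\[
T^-_\alpha(A,B)^{\mu_2}=T^-_\alpha(A,0),\qquad T^+_\alpha(A,B)^{\mu_2}=\coprod_\gamma T^+_{\alpha-\gamma}(A,0)\times J'_\gamma(B).
\]
\end{lemma}

\begin{proof}
We prove (2); the proof of (1) is dual. Represent a fixed point of $Y_\alpha(A,B)$ by a point $(E,w,u)$ with closed orbit. There is an automorphism $g$ of the framed object $E$ with $wg=w$ and $gu=-u$. Write $E=E_0\oplus F$, where $E_0$ is the generalized $1$-eigenspace of $g$ and $F$ is the sum of the other generalized eigenspaces. Then $F$ is unframed, $u$ lies in $V(F)\otimes B$, and $w$ vanishes on $V(F)$. Scaling $F$ shows that $(E,w,u)$ and $(E,w,0)$ have the same image in $Y_\alpha(A,B)$.

On the fixed locus of $T^\pm_\alpha(A,B)$, such an automorphism $g$ exists and is unique, so it is an involution of the universal object. By Definition~\ref{def:Wall}(3), the fixed locus therefore parametrizes the sums $(E_0,w,0)\oplus(F,0,u)$ that lie in $T^\pm_\alpha(A,B)$. Such a sum lies in $T^-_\alpha(A,B)$ exactly when $F=0$ and $(E_0,w)\in T^-_\alpha(A,0)$.

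If the sum lies in $T^+_\alpha(A,B)$, then clearly $(E_0,w)\in T^+_{\alpha-\gamma}(A,0)$ and $(F,u)\in J'_\gamma(B)$. Conversely, assume these two conditions, and take an unframed quotient in which $u$ vanishes. The image of $F$ in it is zero. So it is a quotient of $E_0$, and hence is zero.
\end{proof}

\subsection{Statement and proof}
We set $J_\gamma=J_\gamma(U)$. This is a projective $G$-scheme on which $\mu_2$ acts trivially, and its universal object $F$ is odd. By \S\ref{subsec:Vir}, it has an equivariant class $[J_\gamma]^\vir$.

\begin{theorem}[Wall-crossing]\label{thm:WC}
Suppose that
\begin{equation}\label{eqn:Large}
2v(\gamma)>d(\alpha-\gamma)+\dim Y_\gamma
\end{equation}
for all $\gamma\neq0$ with $\fP_{\alpha-\gamma}\times\fM_\gamma$ non-empty. Let $\T$ be the tangent complex of $\bP_\alpha$, and take $\tau\in H^{d(\alpha)}(\fP_\alpha,\det\T)$. Then
\[
\int_{[M^+_\alpha]^\vir}\tau
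=\sum_{\gamma}\ \int_{[M^-_{\alpha-\gamma}]^\vir\times[J_\gamma]^\vir}
\frac{e^{v(\gamma)}\cdot\tau(E\oplus F)}{e(N_\gamma)\cdot\nu(V(E)^\vee)}.
\]
Each term lies in $W(k)\otimes\Z_{(2)}$, the degree zero part of $H^*_G(\Spec k)[1/e]$. The term for $\gamma=0$ is $\int_{[M^-_\alpha]^\vir}\tau$.
\end{theorem}

\begin{remark}
By Lemma~\ref{lem:Conc}(2), the term for $\gamma$ vanishes if $\fM_\gamma$ carries a perfect complex of odd rank on which the scalar $-1$ acts by $-1$. For representations of a quiver, for instance, only dimension vectors divisible by $2$ can contribute.
\end{remark}

\begin{proof}
Put $v=v(\alpha)$, $T^\pm=T^\pm_\alpha(U,0)$ and $Y'=Y_\alpha(U,0)$. The bundle $\Hom(V,U)$ has rank $2v$ and square determinant. So $\tau\cap[T^\pm]^\vir$ is an untwisted class of degree $2v$. In the first two steps we show that
\begin{equation}\label{eqn:NoWC}
\pi^+_*(\tau\cap[T^+]^\vir)=\pi^-_*(\tau\cap[T^-]^\vir)\in H^G_{2v}(Y').
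\end{equation}
It suffices to prove this on each Borel construction $Y'_j$. Fix $j$ and let $b=\dim B_j$.

\medskip\noindent
{\bf Step 1}. Let $G'$ be a second copy of $\SL_2$, with $U'$, $e'$ and $\nu'$ defined as for $G$. For an integer $c>0$, put
\[
B=(U')^{\oplus c},\qquad\hat T^\pm=T^\pm_\alpha(U,B),\qquad\hat Y=Y_\alpha(U,B).
\]
Let $Z\subset\hat Y$ be the complement described in Lemma~\ref{lem:GIT}(2). For $\gamma\ne0$, the stack $\fT_{\alpha-\gamma}(U,B)\times\fM_\gamma$ is a vector bundle of rank at most $2c(v-1)$ over a stack of finite type that does not depend on $c$. Hence $\dim Z\le C+2c(v-1)$, with $C$ independent of $c$. Choose $c$ so large that $\dim Z<2v+2cv$.

The two classes
\begin{equation}\label{eqn:Hat}
\pi^\pm_*(\tau\cap[\hat T^\pm_j]^\vir)\in H^{G'}_{2v+2cv+b}(\hat Y_j)
\end{equation}
agree on the complement of $Z_j$, by Lemma~\ref{lem:GIT}(2). Since $H^{G'}_{2v+2cv+b}(Z_j)=0$, they are equal.

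\medskip\noindent
{\bf Step 2}. Apply Proposition~\ref{prop:Loc} to the $G'$-schemes $\hat T^\pm_j$, whose fixed loci are given by Lemma~\ref{lem:Fixed}(2). The fixed locus in $\hat Y_j$ is $Y'_j$. So by Lemma~\ref{lem:Conc}(1), the equality of the classes \eqref{eqn:Hat} gives
\begin{equation}\label{eqn:Second}
\pi^-_*\Bigl(\frac{\tau\cap[T^-_j]^\vir}{e'^{\,cv}\,\nu'(V)^c}\Bigr)
=\pi^+_*\Bigl(\frac{\tau\cap[T^+_j]^\vir}{e'^{\,cv}\,\nu'(V)^c}\Bigr)+\sum_{\gamma\ne0}\xi_\gamma
\end{equation}
in $H_*(Y'_j)[e'^{\,\pm1}]$. Here $\xi_\gamma$ is the push-forward of the cap product of a localized cohomology class with
\[
[T^+_{\alpha-\gamma}(U,0)_j]^\vir\times[J'_\gamma(B)]^\vir.
\]
That the virtual class of the fixed locus is this product follows from Definition~\ref{def:Wall}(3).

We now bound the support of $\xi_\gamma$. By (H2), $[M^+_{\alpha-\gamma}]^\vir$ is pushed forward from a closed subset $S_\gamma$ of dimension at most $d(\alpha-\gamma)$. The scheme $T^+_{\alpha-\gamma}(U,0)$ is a vector bundle of rank $2v(\alpha-\gamma)$ over $M^+_{\alpha-\gamma}$. Its virtual class is therefore pushed forward from the preimage $\tilde S_\gamma$ of $S_\gamma$. Thus $\xi_\gamma$ comes from $(Z_\gamma)_j$, where $Z_\gamma\subset Y'$ is the image of $\tilde S_\gamma\times J'_\gamma(B)$. This image is closed and $G$-stable.

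As we saw in the proof of Lemma~\ref{lem:Fixed}, the map to $Y'$ forgets $u$. Hence it factors through $\tilde S_\gamma\times\fM_\gamma$, and then through the good quotient $\tilde S_\gamma\times Y_\gamma$. By \eqref{eqn:Large},
\[
\dim Z_\gamma\le d(\alpha-\gamma)+2v(\alpha-\gamma)+\dim Y_\gamma<2v.
\]

Take the coefficient of $e'^{\,-cv}$ in \eqref{eqn:Second}. It lies in $H_{2v+b}(Y'_j)$, so by this estimate the $\xi_\gamma$ contribute nothing. By \eqref{eqn:Nu}, the other two terms contribute $\pi^\pm_*(\tau\cap[T^\pm_j]^\vir)$. This proves \eqref{eqn:NoWC}.

\medskip\noindent
{\bf Step 3}. Apply Proposition~\ref{prop:Loc} to the $G$-schemes $T^\pm$, using Lemma~\ref{lem:Fixed}(1). The virtual normal bundle of $M^+_\alpha$ is $V^\vee\otimes U$. That of $M^-_{\alpha-\gamma}\times J_\gamma$ is $N_\gamma\oplus(V(E)^\vee\otimes U)$, since $V(F)^\vee\otimes U$ is even. By Lemma~\ref{lem:Conc}(1), the identity \eqref{eqn:NoWC} becomes an identity in $H_*(Y_\alpha)[e^{\pm1}]$. As $Y_\alpha$ is projective, we may push forward to $\Spec k$, and we find
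\[
\int_{[M^+_\alpha]^\vir}\frac{\tau}{e^v\,\nu(V^\vee)}
=\sum_\gamma\int_{[M^-_{\alpha-\gamma}]^\vir\times[J_\gamma]^\vir}
\frac{\tau(E\oplus F)}{e(N_\gamma)\,e^{v(\alpha-\gamma)}\,\nu(V(E)^\vee)}.
\]
By \eqref{eqn:Nu} and (H2), the left-hand side is $e^{-v}\int_{[M^+_\alpha]^\vir}\tau$. Each term on the right has the same degree. Multiplying by $e^v$ completes the proof.
\end{proof}

\section{Walls for pairs on a threefold}\label{sec:Pairs}

Let $X$ be a smooth, projective, geometrically connected threefold over $k$. Fix a very ample line bundle $H$, and write $F(l)=F\otimes H^{\otimes l}$. For families over a base $S$, the symbols $R\Gamma$ and $\RHom$ are taken relative to $S$.

The \emph{curve class} of a $1$-cycle on $X_{\bar k}$ is the element of $\Hom(\Pic X,\Z)$ that it defines. We write $\beta'\le\beta$ if $\beta'$ and $\beta-\beta'$ are classes of effective cycles, possibly zero. Fix a superpositive class $\beta$, and put $d_{\beta'}=-K_X\cdot\beta'$. There are finitely many $\beta'\le\beta$, and they satisfy $0\le d_{\beta'}\le d_\beta$.

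A sheaf $F$ of dimension at most one has a class $(\beta_F,\chi(F))$, where $\beta_F$ is the curve class of its cycle. Its slope is $\mu(F)=\chi(F)/(H\cdot\beta_F)$, which we take to be $+\infty$ in dimension zero.

We fix two constants. First, there is a $c\ge0$ such that $\chi(\sO_C)\ge-c$ for all subschemes $C$ of dimension one and degree at most $H\cdot\beta$. Second, choose an irrational $t_0>0$ such that
\begin{equation}\label{eqn:t0}
H^1(Q\otimes K_X)=0
\end{equation}
whenever $Q$ has dimension at most one and degree at most $H\cdot\beta$, and all its non-zero quotients have slope at least $t_0$. This is possible by Serre vanishing. Indeed, up to twisting by powers of $H$, the one-dimensional Harder-Narasimhan factors of such sheaves form a bounded family.

For $t\ge t_0$, call a pair $s\colon\sO_X\to F$ \emph{$t$-semistable} if every non-zero subsheaf of $F$ has slope at most $t$, and every non-zero quotient of $\coker s$ has slope at least $t$. In particular $F$ is pure. We consider only pairs and sheaves with $\beta_F\le\beta$. We write $I$ for the complex $[\sO_X\to F]$, with $\sO_X$ in degree zero.

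\begin{proposition}\label{prop:PairWall}
Let $t>t_0$ and $\delta\ge0$ be rational. There is a wall whose framed objects are the $t$-semistable pairs with $t(H\cdot\beta_F)-\chi(F)=\delta$, and whose unframed objects are the semistable sheaves of slope $t$. The tangent complexes are $\RHom(I,I)_0[1]$ and $\RHom(F,F)[1]$. We have $d(\beta',n)=d_{\beta'}$, and
\[
N_\gamma=\RHom(I,F)\oplus\RHom(F,I)[2]
\]
at a point $(I,F)$ of $\fP_{\alpha-\gamma}\times\fM_\gamma$.
\end{proposition}

\begin{proof}
Consider maps $\Gamma\otimes\sO_X\to F$, with $\Gamma$ a finite-dimensional vector space. Let $\sA$ consist of those maps for which the additive function
\[
\chi(F)-t(H\cdot\beta_F)+\delta\dim\Gamma
\]
is zero, and is non-positive on all subobjects. This is an abelian category. With $\varphi=\Gamma$, its framed and unframed objects are as stated.

For sheaves, property (a) of Definition~\ref{def:Wall} is Simpson's construction of the moduli space \cite[\S4.3]{HL}. For pairs with $\delta>0$, it is the GIT construction of the moduli space of $\delta$-semistable pairs \cite{Wandel}. Both constructions are defined over $k$. If $\delta=0$, then $F$ is semistable and $s$ is arbitrary. The stack is then affine over the stack of sheaves, with the same good quotient, since the scalars contract $s$. Property (b) is the Rees construction.

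It remains to construct the derived stacks. For $\bM_\gamma$ we take the open substack of the derived stack of perfect complexes on $X$. For $\bP_\alpha$ we use the derived stack of perfect complexes of rank one with trivialized determinant. Its tangent complex is $\RHom(I,I)_0[1]$, and on stable pairs it induces the obstruction theory of \cite{PT}; see \cite{STV}. We claim that the reduced stack of $t$-semistable pairs is the reduction of an open substack.

Consider the following conditions on a complex $I$: it has cohomology only in degrees $0$ and $1$; the sheaf $\sH^0(I)$ is torsion-free; and $\sH^1(I)$ has dimension at most one and satisfies \eqref{eqn:t0}. These conditions are open, by \cite[Appendix]{AB} and semicontinuity. They hold for $t$-semistable pairs, as $\sH^1(I)=\coker s$.

Under these conditions, the trivialization of the determinant makes $\sH^0(I)$ an ideal sheaf. By Serre duality, $\Ext^i(\sH^1(I),\sO_X)=0$ for $i\le2$. So the inclusion of $\sH^0(I)$ extends uniquely to a map $I\to\sO_X$. This map spans $\Hom(I,\sO_X)$, and its cone is a sheaf of dimension at most one. Over a reduced base, the spaces $\Hom(I,\sO_X)$ form a line bundle, compatibly with base change, and the determinant trivializes it. Thus, over reduced bases, families of such complexes are the same as flat families of pairs whose cokernels satisfy \eqref{eqn:t0}. Semistability is open, so the claim follows.

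We check that $\bP_\alpha$ is quasi-smooth. The complexes $I$ and $I\otimes K_X$ lie in the heart of one $t$-structure, so $\Ext^i(I,I)=0$ for $i<0$ and for $i>3$. We have the exact sequence
\[
\Hom(\coker s,F\otimes K_X)\to\Hom(I,I\otimes K_X)\to\Hom(I,K_X)=H^0(K_X).
\]
By Serre duality, $\Ext^3(I,I)_0$ vanishes if the first group does. A non-zero image $Q$ of $\coker s$ in $F\otimes K_X$ would have slope at least $t$. Since $\beta$ is superpositive, the subsheaf $Q\otimes K_X^{-1}$ of $F$ would have slope greater than $t$, which is impossible. The same argument gives $\Ext^3(F,F)=0$ for semistable $F$.

Finally, a point of $\Map(B\mu_2,\bP_\alpha)$ is a decomposition $I=I_+\oplus I_-$. An involution of a pair fixes $s$. So on geometric points $I_+$ is a $t$-semistable pair, and $I_-[1]$ is a semistable sheaf of slope $t$. As $I_+$ has rank one, sending $I$ to $(I_+\otimes\det I_-,I_-[1])$ gives the isomorphism of Definition~\ref{def:Wall}(3). On the reduction $\det I_-$ is canonically trivial, because $I_-$ is supported in codimension two. The formula for $N_\gamma$ is now clear, and that for $d$ is Riemann-Roch.
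\end{proof}

Let $\Sigma$ be the finite set of classes $\gamma=(\beta_\gamma,\chi)$ with $0\ne\beta_\gamma\le\beta$ and slope in $[0,1)$. The non-zero unframed classes on our walls are twists $\gamma(l)$ with $\gamma\in\Sigma$. Tensoring by $H^{\otimes l}$ identifies $\bM_\gamma$ with $\bM_{\gamma(l)}$, and $Y_\gamma$ with $Y_{\gamma(l)}$. Fix an integer $b>c+1$ with
\[
2(b-1)>d_\beta+\dim Y_\gamma\quad\text{for all }\gamma\in\Sigma.
\]
On the walls of slope $t$ we take the functor
\begin{equation}\label{eqn:Test}
V=H^1\bigl(X,F(-b-\lfloor t\rfloor)\bigr).
\end{equation}
All non-zero subsheaves of $F(-b-\lfloor t\rfloor)$ have slope less than $-c$, so this sheaf has no sections. Hence $V$ is exact, and is given by vector bundles. We have $v(\gamma(l))>b-1$, so $V$ is a test functor satisfying \eqref{eqn:Large}.

With this choice, $J_{\gamma(l)}$ and its virtual class do not depend on $l$. We denote them by $J_\gamma$ and $[J_\gamma]^\vir$, and we write $F$ for the universal sheaf of class $\gamma$. Here it matters that \eqref{eqn:Large} involves only the virtual dimensions of the spaces of pairs, since their actual dimensions are unbounded.

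For irrational $t\ge t_0$, let $P^t(\alpha)$ be the space of $t$-semistable pairs of class $\alpha$.

\begin{lemma}\label{lem:Chambers}
1. For a wall of slope $t$ we have $M^\pm_\alpha=P^{t\pm\epsilon}(\alpha)$, for small irrational $\epsilon>0$.\\[2pt]
2. For fixed $n$ and $t\gg0$, we have $P^t(\beta,n)=P_n(X,\beta)$.\\[2pt]
3. $P^{t_0}(\alpha)$ is non-empty for only finitely many $\alpha$.
\end{lemma}

\begin{proof}
The slopes that occur form a discrete set. A subsheaf of $F$ of slope $t$ is the same as an unframed subobject, and a quotient of $\coker s$ of slope $t$ is the same as an unframed quotient. This gives (1).

If $\coker s$ has dimension one, then $n\ge t-c$. So for large $t$, a $t$-semistable pair is a stable pair. The converse holds because the stable pairs of class $(\beta,n)$ form a bounded family. This gives (2).

For (3), a $t_0$-semistable pair has $-c\le\chi(F)\le t_0(H\cdot\beta)$.
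\end{proof}

\section{The determinant of the obstruction theory}\label{sec:Orient}

From now on we fix a spin structure $K_X\cong L^{\otimes2}$. Let $\sC=\coprod_{\beta'}\sC_{\beta'}$ be the seminormalized Chow variety of effective $1$-cycles on $X$. A \emph{family} will mean a flat family of pure one-dimensional sheaves on $X$ over a seminormal scheme $S$. By (H1), seminormality of the base is no restriction. A family $F$ defines a map $\rho\colon S\to\sC$, and we write $\sJ(F)$ for the pull-back of a line bundle $\sJ$ on $\sC$.

Call $\sJ$ \emph{multiplicative} if it is equipped with associative and commutative isomorphisms $\sJ(z+z')\cong\sJ(z)\otimes\sJ(z')$. Put
\[
\lambda(F)=\det R\Gamma(F)\otimes\det\RHom(F,\sO_X).
\]

\begin{proposition}\label{prop:Orient}
There are line bundles $\sI$ on $\sC\times\sC$ and $\sJ$ on $\sC$, multiplicative in each variable, and natural isomorphisms
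\begin{align}
\det\RHom(F',F)&\cong\sI(F',F),\label{eqn:I}\\
\lambda(F)&\cong\sJ(F)\otimes\det R\Gamma(F\otimes L)^{\otimes2}.\label{eqn:J}
\end{align}
The isomorphism \eqref{eqn:I} is compatible with short exact sequences of families in each variable. The isomorphism \eqref{eqn:J} is compatible with them up to sign. The sign is trivial if one of the two outer terms $F_1$ has $\chi(F_1\otimes L^{\otimes i})$ even for $i=0,1,2$.
\end{proposition}

\begin{proof}
Let $Z$ be smooth and projective, and let $\xi\in K_0(Z)$ be supported in codimension greater than $p$. We first describe $\det R\Gamma(\sG\otimes\xi)$, for a flat family $\sG$ of sheaves of dimension $p$ on $Z$.

By \cite[Theorem 1.6]{KV}, the Chow groups of $Z$ are generated by push-forwards of products of divisors, along flat maps $f\colon Z'\to Z$ with $Z'$ smooth and projective. Descending induction on the codimension filtration shows that $\xi$ is a sum of classes
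\begin{equation}\label{eqn:KV}
\pm f_*\prod_{i=1}^s(1-L_i^{-1}),\qquad s>p+\dim f,
\end{equation}
with the line bundles $L_i$ globally generated. Lift this equality to an isomorphism of virtual objects, in the sense of \cite{Deligne}. Then $\det R\Gamma(\sG\otimes\xi)$ is identified with a tensor product of the lines
\[
\det R\Gamma\Bigl(f^*\sG\otimes\prod_i(1-L_i^{-1})\Bigr)^{\pm1},
\]
compatibly with exact sequences in $\sG$.

The fibers of $f^*\sG$ have dimension less than $s$. Tensor $f^*\sG$ with the Koszul complex of the universal sections of the $L_i$, and push forward to $S\times\prod_i|L_i|$. The resulting complex is generically acyclic on each fiber over $S$. By Knudsen-Mumford \cite{KM}, its determinant has a canonical section, which is multiplicative in exact sequences. On each fiber, this section is the resultant form of the $(s-1)$-dimensional cycle of $f^*\sG$. It identifies the inverse of $\det R\Gamma(f^*\sG\otimes\prod_i(1-L_i^{-1}))$ with the line spanned by that form. If $s>p+\dim f+1$, the form is constant and the line is trivial.

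We apply this twice. First take $Z=X\times X$, let $\xi$ be the class of the diagonal, and let $\sG=\mathcal{E}xt^2(F',\sO)\boxtimes F$. The sheaf $\sG$ is flat over $S$, with two-dimensional fibers, and is exact in $F$ and $F'$. We have $R\Gamma(\sG\otimes\xi)=\RHom(F',F)[2]$. Second, take $Z=X$, $\xi=(1-L)^2$ and $\sG=F$.

In both cases the resultant forms depend, up to scalars, only on the cycles of $F$ and $F'$. We claim that they define morphisms from $\sC\times\sC$, respectively $\sC$, to projective spaces. Indeed, each $\sC_{\beta'}$ is covered by the images of finitely many of the projective schemes $P_n(X,\beta')$. Hence the graphs of these maps are closed. They are finite and geometrically bijective over a seminormal scheme in characteristic zero, so they are graphs of morphisms.

Let $\sI$ and $\sJ$ be the corresponding tensor products of tautological line bundles. Multiplication of forms makes them multiplicative. This gives \eqref{eqn:I}, and also an isomorphism
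\[
\det R\Gamma(F)\otimes\det R\Gamma(F\otimes L)^{\otimes-2}\otimes\det R\Gamma(F\otimes K_X)\cong\sJ(F).
\]
Serre duality turns the latter into \eqref{eqn:J}. The only signs come from interchanging determinant lines of the two outer terms of an exact sequence. They are trivial if the lines of one of these terms are all even.
\end{proof}

We fix these isomorphisms once and for all, and we define a line bundle $\sL$ on $\sC$ by
\[
\sL(z)=\sI(z,z)\otimes\sJ(z).
\]
For a family of pairs, the triangle $I\to\sO_X\to F$ gives
\begin{equation}\label{eqn:Twist}
\det\RHom(I,I)_0\cong\det\RHom(F,F)\otimes\lambda(F)^{-1}\cong\sL(F)\quad\text{modulo squares}.
\end{equation}
Thus classes twisted by $\sL(F)$ can be integrated over all our spaces of pairs.

\begin{remark}\label{rem:P3}
For $X=\P^3$, let $x$ and $y$ be the classes $1-\sO(-1)$ on the two factors of $X\times X$. The class of the diagonal is $\sum_{a=0}^3x^ay^{3-a}$ plus monomials of higher degree. We use this expression in \eqref{eqn:KV}, with $f$ the identity. The higher monomials give trivial lines. The monomials $x^ay^{3-a}$ and $x^{3-a}y^a$ give the same line at a point $(z,z)$. Also $(1-L)^2=4x^2-4x^3$. So $\sL$ is a square.

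For $X=(\P^1)^3$, the leading terms of the diagonal and of $(1-L)^2$ are $\prod_i(x_i+y_i)$ and $2\sum_{i<j}x_ix_j$. The same argument shows that $\sL$ is a square.
\end{remark}

\section{Rationality}\label{sec:Rat}

We keep the notation of \S\ref{sec:Pairs} and \S\ref{sec:Orient}, and we replace each $J_\gamma$ with its seminormalization. We first need to control the Euler classes in the wall-crossing formula.

\begin{lemma}\label{lem:Unip}
Let $S$ have trivial $G$-action, and let $Q$ be a perfect complex on $X\times S$. Let $N=R\Gamma(F\otimes Q)$, an odd complex on $S\times J_\gamma$. Then $e(N)^2e^{-\rk N}$ is unipotent in $H^*_G(S\times J_\gamma)[1/e]$.
\end{lemma}

\begin{proof}
The class in question is multiplicative in $Q\in K_0(X\times S)$. Since $(H-1)^4=0$, this group is generated by vector bundles $Q$ such that $F\otimes Q$ has no higher cohomology on the fibers. So we may assume that $N$ is a vector bundle.

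Let $\Gamma\subset G$ be a reductive subgroup fixing a geometric point $(F,w)$ of $J_\gamma$. Then $\Gamma$ acts on $F$, and $w\colon V(F)\to U$ is equivariant. Suppose an element $a$ of the group algebra acts by zero on $U$. Then $w$ vanishes on the subobject $aF$, so $aF=0$. Thus the group algebra acts on the fiber of $N$ through its image in $\End(U)$. As a representation of $\Gamma$, that image is a summand of $\End(U)\cong U^{\oplus2}$. It follows that the fiber of $N$ is a quotient of a sum of copies of $U$.

Pass to an equivariant Jouanolou cover of $S\times J_\gamma$. Its closed orbits have reductive stabilizers, and equivariant maps $U\otimes\sO\to N$ extend from closed orbits. So these maps generate $N$ along each closed orbit, and hence everywhere. We obtain an equivariant surjection $U^{\oplus m}\otimes\sO\to N$.

Stratify the cover by the ranks of the restrictions of this map to $U^{\oplus i}$, for $i\le m$. On each stratum, $N$ is filtered with graded pieces that are quotient bundles of $U\otimes\sO$. If one of these has rank one, then $e$ and $e(N)$ both vanish on the stratum. Otherwise the non-zero pieces are isomorphic to $U\otimes\sO$. In both cases $e(N)^2-e^{\rk N}$ vanishes on the stratum. Now apply Lemma~\ref{lem:Strata} to each Borel construction; the number of strata is the same for all of them.
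\end{proof}

Call a function from $\Z^s$ to an abelian group \emph{quasi-polynomial} if, for some $M$ and $D$, it is killed by each of the operators $(\sigma_i^M-1)^D$. Here $\sigma_i$ is the shift in the $i$th variable. Such a function is a finite sum of fixed elements multiplied by integer-valued quasi-polynomials. Products of quasi-polynomial functions are quasi-polynomial. Moreover, by the binomial theorem:
\begin{enumerate}
\item[($*$)] If $x$ is an element of a commutative ring with $x^2$ unipotent, and $P$ is an integer-valued polynomial, then $l\mapsto x^{P(l)}$ is quasi-polynomial.
\end{enumerate}
We will combine this with the identity
\begin{equation}\label{eqn:Binom}
H^l=\sum_{a=0}^3\binom la\eta^a\in K_0(X),\qquad\eta=H-1,
\end{equation}
in which $\eta$ has rank zero.

\begin{definition}
A \emph{universal class of type $\beta'$} assigns to each family $F$ over $S$, of curve class $\beta'$, an element $\tau(F)\in H^{d_{\beta'}}(S,\sL(F))$. It must be compatible with isomorphisms and with pull-back.

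A collection $(\tau_m)_{m\in\Z^s}$ of universal classes of type $\beta'$ is \emph{quasi-polynomial} if the following holds. For all families $F_1,\ldots,F_r$ over a common base, whose curve classes have sum $\beta'$, the function
\[
(m,l_1,\ldots,l_r)\mapsto\tau_m\bigl(F_1(l_1)\oplus\cdots\oplus F_r(l_r)\bigr)
\]
is quasi-polynomial. This makes sense, because the cycle of the direct sum does not depend on the $l_i$.
\end{definition}

By \eqref{eqn:Twist}, a universal class gives a class on each $\fP_\alpha$ of the appropriate curve class, as required in Theorem~\ref{thm:WC}.

We next write the terms of that theorem as operators on universal classes. Take $\gamma\in\Sigma$, $l\in\Z$, and a universal class $\tau$ of type $\beta'$. Let $F'$ be a family over $S$ of curve class $\beta'-\beta_\gamma$. On $S\times J_\gamma$, put
\[
\varepsilon(F',l)=\frac{e\bigl(\RHom(F',F(l))\bigr)\cdot e\bigl(\RHom(F(l),F')\bigr)}{e\bigl(R\Gamma(F(l))\oplus\RHom(F(l),\sO_X)\bigr)}\cdot\nu\bigl(R\Gamma(F'(-b-l))^\vee\bigr).
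\]
If $F'$ underlies a pair $E$ on the wall of $\gamma(l)$, this is $e(N_{\gamma(l)})^{-1}\nu(V(E)^\vee)^{-1}$, by Proposition~\ref{prop:PairWall} and \eqref{eqn:Test}. Define $(\Phi_{\gamma,l}\tau)(F')$ to be the coefficient of $e^0$ in
\begin{equation}\label{eqn:Phi}
\int_{[J_\gamma]^\vir}e^{v(\gamma)}\cdot\tau(F'\oplus F(l))\cdot\varepsilon(F',l)\ \in\ H^*(S,\sL(F'))[e^{\pm1}].
\end{equation}

We explain the twists. By Proposition~\ref{prop:Orient}, the integrand is twisted by $\sL(F')\otimes\sI(F,F)$. The class $[J_\gamma]^\vir$ is twisted by
\[
\det\RHom(F,F)=\det\RHom(F(l),F(l)),
\]
and we identify this with $\sI(F,F)$ by applying \eqref{eqn:I} to $F(l)$. By Lemma~\ref{lem:Conc}(2), only those components of $J_\gamma$ contribute on which $\chi(F\otimes A)$ is even for all vector bundles $A$ on $X$. On these components the signs in Proposition~\ref{prop:Orient} are trivial. So our identifications agree with those induced by \eqref{eqn:Twist} in Theorem~\ref{thm:WC}.

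The element \eqref{eqn:Phi} is homogeneous of degree $d_{\beta'-\beta_\gamma}$. Thus $\Phi_{\gamma,l}\tau$ is a universal class of type $\beta'-\beta_\gamma$. The other coefficients of \eqref{eqn:Phi} have the wrong degree, and integrate to zero over a space of pairs. So for rational $t>t_0$, Theorem~\ref{thm:WC} and Lemma~\ref{lem:Chambers}(1) give
\begin{equation}\label{eqn:Step}
\int_{[P^{t+\epsilon}(\alpha)]^\vir}\tau=\int_{[P^{t-\epsilon}(\alpha)]^\vir}\tau
+\sum_{\mu(\gamma)+l=t}\ \int_{[P^{t-\epsilon}(\alpha-\gamma(l))]^\vir}\Phi_{\gamma,l}\tau.
\end{equation}
(If the number $\delta$ determined by $t$ and $\alpha$ is negative, all the spaces in this formula are empty.)

\begin{lemma}\label{lem:QP}
If $(\tau_m)_m$ is quasi-polynomial, then so is $(\Phi_{\gamma,l}\tau_m)_{m,l}$.
\end{lemma}

\begin{proof}
Fix families $F_1,\ldots,F_r$ over $S$, and put $F'=\bigoplus_iF_i(l_i)$. We first show that $\varepsilon(F',l)$ is quasi-polynomial in $(l,l_1,\ldots,l_r)$.

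For vector bundles $A',A$ on $X$, let
\[
x_i(A',A)=e\bigl(\RHom(F_i\otimes A',F\otimes A)\bigr).
\]
By \eqref{eqn:I}, this is a unit of degree zero, twisted by the power $\rk A'\cdot\rk A$ of $\sI(F_i,F)$. It is multiplicative in exact sequences in each variable, so it extends to $K_0(X)\times K_0(X)$. By \eqref{eqn:Binom},
\[
x_i(H^{l_i},H^l)=x_i(1,1)\cdot\prod_{(a',a)\ne(0,0)}x_i(\eta^{a'},\eta^a)^{\binom{l_i}{a'}\binom la}.
\]
The elements in the product are untwisted, and by Lemma~\ref{lem:Unip} their squares are unipotent. By ($*$), the left-hand side is quasi-polynomial.

The same argument applies to $\RHom(F\otimes A,F_i\otimes A')$. By Serre duality, this is the shifted dual of a complex as in Lemma~\ref{lem:Unip}. It also applies to $R\Gamma(F\otimes A)\oplus\RHom(F\otimes A,\sO_X)$. This complex has rank $d_{\beta_\gamma}\cdot\rk A$, and by \eqref{eqn:J} its Euler class is twisted by the power $\rk A$ of $\sJ(F)$. Finally, the factor $\nu$ is multiplicative and unipotent, so \eqref{eqn:Binom} and ($*$) apply to it as well.

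The identification of the twist of $[J_\gamma]^\vir$ also depends on $l$. Apply \eqref{eqn:I} to the two sides of
\[
\RHom(F\otimes A',F\otimes A)=\RHom(F,F\otimes A'^\vee\otimes A).
\]
The two results differ by an invariant invertible function $y(A',A)$ on $J_\gamma$, which is multiplicative in each variable. The identification for $l$ therefore differs from that for $l=0$ by $\langle y(H^l,H^l)\rangle$. This is quasi-polynomial in $l$, by (H1), \eqref{eqn:Binom} and ($*$).

Altogether, $(\Phi_{\gamma,l}\tau_m)(F')$ is a finite sum of terms of the following form: an integer-valued quasi-polynomial, multiplied by the coefficient of $e^a$ in
\[
\int_{[J_\gamma]^\vir}x\cdot\tau_m\bigl(F_1(l_1)\oplus\cdots\oplus F_r(l_r)\oplus F(l)\bigr).
\]
Here the integer $a$ and the non-localized class $x\in H^*_G(S\times J_\gamma)$ do not depend on $m$, $l$ or the $l_i$. By \S\ref{subsec:Equiv}, this coefficient is an additive function of the restriction of $\tau_m(\cdots)$ to one fixed scheme $S\times(J_\gamma)_j$. On that scheme $F_1,\ldots,F_r,F$ are families, so the restriction is quasi-polynomial by hypothesis.
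\end{proof}

\begin{theorem}[Rationality]\label{thm:Rat}
Let $X$ be a smooth projective spin threefold over a field $k$ of characteristic zero, and let $\beta$ be superpositive. Take $\theta\in H^a(\sC_\beta,\sW(\sL))$, vector bundles $A_i$ on $X$, and $m_i\ge0$ with $a+4\sum_im_i=d_\beta$. Put
\[
\tau(F)=\rho^*\theta\cdot\prod_ip_{m_i}\bigl(R\Gamma(F\otimes A_i)\bigr),\qquad
Z(q)=\sum_nq^n\int_{[P_n(X,\beta)]^\vir}\tau,
\]
where the integrals are defined by \eqref{eqn:Twist}. Then there are $M,D>0$ such that
\[
(1-q^M)^DZ(q)\in W(k)[q,q^{-1}].
\]
\end{theorem}

\begin{proof}
The class $\rho^*\theta$ does not change if we twist summands of $F$. The total Pontryagin class is multiplicative and unipotent. So by \eqref{eqn:Binom} and ($*$), the collection consisting of the single class $\tau$ is quasi-polynomial.

Start from $P_n(X,\beta)=P^t(\beta,n)$ with $t\gg0$, and decrease $t$ to $t_0$. We cross finitely many slopes, and at each of them we apply \eqref{eqn:Step} to all the terms obtained so far. This gives
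\[
\int_{[P_n(X,\beta)]^\vir}\tau=\sum\int_{[P^{t_0}(\alpha_0)]^\vir}\Phi_{\gamma_r,l_r}\cdots\Phi_{\gamma_1,l_1}\tau.
\]
The sum is over $r\ge0$ and the decompositions $(\beta,n)=\alpha_0+\sum_i\gamma_i(l_i)$, with $\gamma_i\in\Sigma$ and
\begin{equation}\label{eqn:Cone}
\mu(\gamma_1)+l_1>\cdots>\mu(\gamma_r)+l_r>t_0.
\end{equation}
We have $r\le H\cdot\beta$. By Lemma~\ref{lem:Chambers}(3), only finitely many tuples $(\alpha_0,\gamma_1,\ldots,\gamma_r)$ occur as $n$ varies. Fix one. By Lemma~\ref{lem:QP}, the integral is a quasi-polynomial function of $(l_1,\ldots,l_r)$.

Put $n_i=l_i-l_{i+1}$, with $l_{r+1}=0$. Then \eqref{eqn:Cone} says that each $n_i$ is at least some constant. Moreover
\[
n=\text{constant}+\sum_ih_in_i,\qquad h_i=H\cdot(\beta_{\gamma_1}+\cdots+\beta_{\gamma_i})>0.
\]
A quasi-polynomial function of the $l_i$ is a quasi-polynomial function of the $n_i$. Suppose it is killed by the operators $(\sigma_i^{M'}-1)^{D'}$. Then multiplying the contribution of our tuple by $\prod_i(1-q^{h_iM'})^{D'}$ leaves a finite sum.

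This proves the theorem in $W(k)\otimes\Z_{(2)}$. The coefficients of $(1-q^M)^DZ(q)$ lie in $W(k)$, which injects into that ring. So almost all of them vanish in $W(k)$.
\end{proof}

\begin{remark}
1. Suppose $\sL$ is a square, as in Remark~\ref{rem:P3}, and take $\theta=1$. The same integrals can then be formed in Chow-Witt theory, giving elements of $\GW(k)\subset\Z\times W(k)$. By Grothendieck-Riemann-Roch, their ranks are fixed linear combinations of classical descendent invariants. The series of ranks is therefore rational, with poles only at zero and at roots of unity, by \cite{AJ}. Together with Theorem~\ref{thm:Rat}, this gives rationality with coefficients in $\GW(k)$.\\[2pt]
2. We sketch an example in which $Z(q)$ is not a Laurent polynomial; it is not used above. Let $k=\R$, let $S\subset\P^3$ be a smooth sextic with no real points, and put $X=S\times\P^1$. Let $\beta$ be twice the class of $\P^1$, so that $d_\beta=4$ and $\sC_\beta=\Sym^2S$. Away from codimension two, $\sI$ is trivial and $\sJ$ is the norm of $K_S^{-1}=\sO_S(-2)$. Hence $\sL$ is a square.

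The real points of $P_{2m}(X,\beta)$ form the quotient of $(S\times\P^{m-1})(\C)$ by complex conjugation, and the moduli space is smooth near them. Let $h$ be the hyperplane class of $\P^{m-1}$. For $m\ge2$, the obstruction bundle has Euler class $c_1(S)(c_1(S)-h)^{m-2}$, and $p_1(R\Gamma(F))$ pulls back to $mh^2$. Real realization then gives the signature $\pm12m(m-2)$ for the coefficient of $q^{2m}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anan} A.~Ananyevskiy, \emph{The special linear version of the projective bundle theorem}. Compos. Math. 151 (2015).

\bibitem{AJ} R.~Anderson, D.~Joyce, \emph{The Pandharipande-Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds}. arXiv:2604.05664.

\bibitem{AB} D.~Arcara, A.~Bertram, \emph{Bridgeland-stable moduli spaces for $K$-trivial surfaces}, with an appendix by M.~Lieblich. J. Eur. Math. Soc. 15 (2013).

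\bibitem{Bridgeland} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants}. J. Amer. Math. Soc. 24 (2011).

\bibitem{Cisinski} D.-C.~Cisinski, \emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie}. Ann. of Math. 177 (2013).

\bibitem{DAngelo} A.~D'Angelo, \emph{Virtual localisation formula for $SL_\eta$-oriented theories}. arXiv:2411.06570.

\bibitem{DJK} F.~D\'eglise, F.~Jin, A.~A.~Khan, \emph{Fundamental classes in motivic homotopy theory}. J. Eur. Math. Soc. 23 (2021).

\bibitem{Deligne} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}. Contemp. Math. 67 (1987).

\bibitem{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}. Invent. Math. 135 (1999).

\bibitem{Hoyois} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy theory}. Adv. Math. 305 (2017).

\bibitem{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd edition. Cambridge University Press, 2010.

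\bibitem{Joyce} D.~Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}. arXiv:2111.04694.

\bibitem{KaMo} I.~Karpov, M.~Moreira, \emph{Rationality and symmetry of stable pairs generating series of Fano 3-folds}. arXiv:2604.06023.

\bibitem{Khan} A.~A.~Khan, \emph{Virtual fundamental classes of derived stacks I}. arXiv:1909.01332.

\bibitem{KM} F.~Knudsen, D.~Mumford, \emph{The projectivity of the moduli space of stable curves I: preliminaries on ``det'' and ``Div''}. Math. Scand. 39 (1976).

\bibitem{KV} J.~Koll\'ar, C.~Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}. Ann. of Math. 200 (2024); arXiv:2311.04714.

\bibitem{LevineBG} M.~Levine, \emph{Motivic Euler characteristics and Witt-valued characteristic classes}. Nagoya Math. J. 236 (2019).

\bibitem{LevineVirt} M.~Levine, \emph{The intrinsic stable normal cone}. Algebr. Geom. 8 (2021).

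\bibitem{LevineLoc} M.~Levine, \emph{Virtual localization in equivariant Witt cohomology}. arXiv preprint, 2022; version of November 2024.

\bibitem{LV} M.~Levine, A.~M.~Viergever, \emph{Quadratic Donaldson-Thomas invariants for $(\P^1)^3$ and some other smooth proper toric threefolds}. arXiv:2503.14420.

\bibitem{Marian} A.~Marian, \emph{On the intersection theory of Quot schemes and moduli of bundles with sections}. J. Reine Angew. Math. 610 (2007).

\bibitem{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov, R.~Pandharipande, \emph{Gromov-Witten theory and Donaldson-Thomas theory I, II}. Compos. Math. 142 (2006).

\bibitem{MR} S.~Meinhardt, M.~Reineke, \emph{Donaldson-Thomas invariants versus intersection cohomology of quiver moduli}. J. Reine Angew. Math. 754 (2019).

\bibitem{Mochizuki} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}. Lecture Notes in Math. 1972, Springer, 2009.

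\bibitem{PT} R.~Pandharipande, R.~P.~Thomas, \emph{Curve counting via stable pairs in the derived category}. Invent. Math. 178 (2009).

\bibitem{Ross} J.~Ross, \emph{The Hilbert-Chow morphism and the incidence divisor}. arXiv:1009.5898.

\bibitem{STV} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}. J. Reine Angew. Math. 702 (2015).

\bibitem{Thaddeus} M.~Thaddeus, \emph{Stable pairs, linear systems and the Verlinde formula}. Invent. Math. 117 (1994).

\bibitem{Toda} Y.~Toda, \emph{Generating functions of stable pair invariants via wall-crossings in derived categories}. Adv. Stud. Pure Math. 59 (2010).

\bibitem{Viergever} A.~M.~Viergever, \emph{Low degree motivic Donaldson-Thomas invariants of the three-dimensional projective space}. arXiv preprint, 2023.

\bibitem{Wandel} M.~Wandel, \emph{Moduli spaces of semistable pairs in Donaldson-Thomas theory}. Manuscripta Math. 147 (2015); arXiv:1011.3328.

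\end{thebibliography}

\end{document}
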